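\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\pd}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\HH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\BB}{\mathfrak B}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfu}{\mathsf u}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
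\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp well-posedness of current-vortex sheets]{Sharp Local Well-posedness of the Incompressible Current-Vortex Sheet Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that three-dimensional incompressible current-vortex sheets are locally well-posed, in the sense of Hadamard, in $H^s$ for every real $s>\frac52$. With surface tension this holds for all data. Without surface tension it holds near a given state if and only if that state satisfies the strict Syrovatskij condition. Under this condition the lifespan is independent of the surface tension, and the solutions converge strongly as the surface tension vanishes. The interface need not be a graph, and the two plasma regions need not be simply connected. The threshold $\frac52$ cannot be reached or lowered.
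\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formulations of the problems}
Let $\Om$ be a bounded connected open subset of $\R^3$ or of $\T^2\times\R$, with $C^\infty$ boundary. At time $t$, a closed embedded surface $\Gamma_t\subset\Om$ divides $\Om$ into two connected open sets $\Om_t^\pm$, filled with ideal plasmas of constant densities $\rho_\pm>0$. The velocity $v$, the magnetic field $h$ and the total pressure $p$ obey
\begin{equation}\tag{MHD}
\begin{cases}
\pd_tv+v\cdot\nabla v+\rho_\pm^{-1}\nabla p=h\cdot\nabla h,\\
\pd_th+v\cdot\nabla h=h\cdot\nabla v,\\
\Div v=\Div h=0
\end{cases}
\qquad\text{in }\Om_t^\pm .
\end{equation}
Let $n$ be the unit normal of $\Gamma_t$ pointing out of $\Om_t^+$, let $\kappa=\Div_{\Gamma_t}n$, and let $\tilde n$ be the outer normal of $\pd\Om$. We write $f_\pm$ for the restriction of $f$ to $\Om^\pm_t$ and $\jump f=f_+-f_-$. The boundary conditions are
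\begin{equation}\tag{BC}
\begin{cases}
v_+\cdot n=v_-\cdot n=\text{the normal speed of }\Gamma_t,\\
h_\pm\cdot n=0,\qquad \jump p=\alpha^2\kappa&\text{on }\Gamma_t,\\
v\cdot\tilde n=h\cdot\tilde n=0&\text{on }\pd\Om,
\end{cases}
\end{equation}
where $\alpha\in[0,1]$ measures the surface tension.

\subsection{Physical background}
A jump in the tangential velocity drives the Kelvin--Helmholtz instability, while capillarity and magnetic tension resist the bending of the interface. With $\lambda_\pm=\rho_\pm/(\rho_++\rho_-)$, the balance between shear and magnetic tension is measured by
\begin{equation}\label{Ups}
\Upsilon=\min_{\xi\in\mathrm T\Gamma,\ |\xi|=1}\Big\{\lambda_+(h_+\cdot\xi)^2+\lambda_-(h_-\cdot\xi)^2-\lambda_+\lambda_-(\jump v\cdot\xi)^2\Big\}.
\end{equation}
This quadratic form is nonnegative in a direction orthogonal to $\jump v$, so it is positive definite exactly when its determinant is positive. Hence $\Upsilon>0$ is the strict form of the condition of Syrovatskij \cite{Sy}:
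\[
(\rho_++\rho_-)|h_+\times h_-|^2>\rho_+|h_+\times\jump v|^2+\rho_-|h_-\times\jump v|^2\qquad\text{on }\Gamma .
\]

\subsection{Previous works}
For interfaces given by graphs and $\alpha=0$, a priori estimates were obtained by Trakhinin \cite{Tr} and Coulombel--Morando--Secchi--Trebeschi \cite{CMST} under a stronger stability condition. Sun--Wang--Zhang \cite{SWZ} proved existence and uniqueness under $\Upsilon>0$, for graphs in $\T^2\times(-1,1)$ and $v,h\in H^s$ with an integer $s\ge3$. Li--Li \cite{LL} added surface tension in that geometry and studied the limit $\alpha\to0$.

The work closest to ours is that of Liu--Xin \cite{LX}, who removed the graph assumption by adapting the geometric method of Shatah--Zeng \cite{SZ1,SZ2}. They take $s=\frac32k$ with an integer $k$. With surface tension and simply connected $\Om_t^\pm$, they obtain existence for $k\ge2$, and uniqueness and continuous dependence for $k\ge3$. In $\T^2\times(-1,1)$, with $\Upsilon>0$ and $k\ge3$, they treat $\alpha=0$ and prove weak convergence of a subsequence as $\alpha\to0$.

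For a single plasma surrounded by a field-free vacuum, the range $s>\frac52$ has been reached under the Taylor sign condition by Ifrim--Pineau--Tataru--Taylor \cite{IPTT}; see also Hao--Yang \cite{HY}, and Luo--Yang \cite{LY} for low-regularity a priori estimates with surface tension. These results do not cover two plasmas. On the negative side, the Euler equations in $\R^3$ are ill-posed in $H^s$ for $s=\frac52$ (Bourgain--Li \cite{BL}) and for $0<s<\frac52$ (Luo \cite{Luo}). Kelvin--Helmholtz ill-posedness goes back to Ebin \cite{Eb}, and Xie--Guo--Zhao \cite{XGZ} treated it for incompressible MHD with a transverse field.

This paper establishes well-posedness of (MHD)--(BC) for all $s>\frac52$ in general geometry, and shows that the hypotheses on $s$ and on $\Upsilon$ are both necessary.

\section{Main Results}

\subsection{Charts, states and solutions}\label{sec chart}
A \emph{chart} consists of a closed smooth Riemannian surface $\Sigma$ and a smooth embedding of $\Sigma\times[-\delta,\delta]$ in $\Om$, with coordinates $(x',y)$ in which the Lebesgue measure is $d\Sigma\,dy$. We require that $\Sigma=\{y=0\}$ divide $\Om$ into connected sets $\Om_*^\pm$, with $\Om_*^+$ on the side $y<0$. The components of a vector $w$ in these coordinates are $(w',w^y)$. The norms of $H^r(\Om\setminus\Sigma)$ and $H^r(\Sigma)$ are written $\|\cdot\|_r$ and $|\cdot|_r$.

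Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put $\Lambda=(1-\Delta_\Sigma)^{1/2}$. The extension $E\gamma=\chi(y/\delta)\chi(y\Lambda)\gamma$ satisfies $\|E\gamma\|_{r}\lesssim|\gamma|_{r-1/2}$ for $r\ge0$. If $\|\pd_yE\gamma\|_{L^\infty}<1$, then
\[
\Phi(x',y)=(x',y+E\gamma),
\]
extended by the identity, is a diffeomorphism of $\Om$ that takes $\Sigma$ to $\Gamma=\{y=\gamma(x')\}$.

Every interface of class $H^{s+1/2}$, $s>\frac52$, has this form in some chart. Indeed, write it as a graph in a smooth collar, reparametrize $y$ to normalize the volume, and subtract from $y$ a smooth approximation of the height function. Since our results are local in time, we fix a chart.

A \emph{state} is a triple $\sfu=(\Gamma,v,h)$ with $\Gamma$ as above, where $v_\pm,h_\pm$ are solenoidal, tangent to $\pd\Om$, and $\jump v\cdot n=h_\pm\cdot n=0$. The space $\bH^s_\alpha$ consists of the states for which
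\begin{equation}\label{size}
|\gamma|_{s+\frac12}+\alpha|\gamma|_{s+1}+\|(v,h)\circ\Phi\|_s
\end{equation}
is finite; the middle term is absent if $\alpha=0$. The distance $d_{s,\alpha}$ is the same norm of the difference of two triples $(\gamma,v\circ\Phi,h\circ\Phi)$. For $M>1$, let $\BB^s_\alpha(M)$ be the set of states such that \eqref{size} is at most $M$, $|\pd_yE\gamma|\le1-1/M$, and
\[
\alpha\ge1/M\qquad\text{or}\qquad\Upsilon\ge1/M .
\]

A \emph{solution of class $H^s$} on $[0,T]$ is a bounded curve in $\bH^s_\alpha$, with $\sup|\pd_yE\gamma|<1$, $\gamma$ Lipschitz in $t$, $\pd_t((v,h)\circ\Phi)\in L^\infty_tH^1$ and $p\circ\Phi\in L^\infty_tH^2$, which satisfies (MHD)--(BC) almost everywhere. The problem is \emph{locally well-posed near a state} if there are $T>0$ and a neighborhood of that state with the following property. Each datum in the neighborhood generates a unique solution of class $H^s$ on $[0,T]$, and the solution map is continuous into $C([0,T];\bH^s_\alpha)$.

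\subsection{The stabilization effect of the surface tension}
\begin{thm}[$\alpha>0$ case]\label{thm st}
Let $s>\frac52$ and $0<\alpha\le1$. Then (MHD)--(BC) is locally well-posed near every state of $\bH^s_\alpha$.
\end{thm}
Taking $h=0$, one obtains the same statement for two-phase Euler flows with vorticity and surface tension.

\subsection{The stabilization effect of the Syrovatskij condition}
\begin{thm}[$\alpha=0$ case]\label{thm syro}
Let $s>\frac52$ and $\alpha=0$. Then (MHD)--(BC) is locally well-posed near a state of $\bH^s_0$ if and only if $\Upsilon>0$ for that state. If $\Upsilon\le0$, every neighborhood of the state contains data that generate no solution of class $H^s$ on any time interval.
\end{thm}

The condition $\Upsilon>0$ forces $\Gamma$ to be a torus. Conversely, every smooth embedded torus, knotted or not, carries such states: take $v=0$ and let $h_\pm$ be solenoidal extensions of a tangent frame. In particular, the theorem covers a toroidal plasma column inside a vessel.

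\begin{thm}[Uniform lifespan and $\alpha\to0$ limit]\label{thm lim}
Let $s>\frac52$ and $M>1$. There are $T,C>0$, independent of $\alpha\in[0,1]$, with the following properties.
\begin{enumerate}
\item Each datum in $\BB^s_\alpha(M)$ generates a solution in $C([0,T];\BB^s_\alpha(C))$. If the datum also lies in $\bH^{s_1}_\alpha$ with $s_1>s$, the solution lies in $C([0,T];\bH^{s_1}_\alpha)$.
\item Let $\sfu^\alpha$ be the solutions with data $\sfu^\alpha_0\in\BB^s_\alpha(M)$. If $d_{s,0}(\sfu_0^\alpha,\sfu_0^0)+\alpha|\gamma_0^\alpha|_{s+1}\to0$ as $\alpha\to0$, then $\sfu^\alpha\to\sfu^0$ in $C([0,T];\bH^s_0)$. Moreover,
\[
\sup_{[0,T]}d_{1,0}(\sfu^\alpha,\sfu^0)\le C\big(d_{1,0}(\sfu^\alpha_0,\sfu^0_0)+\alpha\big),
\]
and the last $\alpha$ can be replaced by $\alpha^2$ if $s\ge3$.
\end{enumerate}
\end{thm}

\subsection{Optimality of the Sobolev index}
In the next statement, $H^s(\Om_t^\pm)$ carries the norm of restrictions of functions in $H^s(\T^2\times\R)$.

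\begin{thm}\label{thm ill}
Let $\Om=\T^2\times(-1,1)$, $0\le\alpha\le1$ and $\frac32<s\le\frac52$. There is a smooth equilibrium $(\Gamma_0,0,h_0)$ with $\Upsilon>0$ such that the following holds for every $\epsilon>0$. There is a solenoidal $v_0\in C_c^\infty(\Om\setminus\Gamma_0)$ with $\|v_0\|_{H^s}<\epsilon$ for which $(\Gamma_0,v_0,h_0)$ generates no smooth solution on $[0,\epsilon]$ with $\sup_t\|v_\pm(t)\|_{H^s(\Om_t^\pm)}\le1/\epsilon$.
\end{thm}

\begin{rk}
We assume a smooth wall, whereas \cite{LX} allows a wall of finite regularity. Also, the equilibrium in Theorem \ref{thm ill} has a region where $h_0=0$. We do not claim that $\frac52$ is optimal for restricted classes of magnetic fields; compare \cite{Gi} in the whole space.
\end{rk}

\subsection{Main ideas}
As in \cite{SWZ}, the height function solves a second order equation whose wave part is hyperbolic when $\Upsilon>0$. As in \cite{SZ2,LX}, its top order derivatives are estimated through the mean curvature. We depart from these works at two points.

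First, we do not recover $v$ and $h$ from the vorticity and the current. We pull back $v\pm h$ as one-forms and apply the Leray projector of the fixed smooth domains $\Om_*^\pm$. The projections solve transport equations without loss of derivatives, and they determine $v$ and $h$ through a scalar Neumann problem. The topology therefore plays no role.

Second, capillarity enters through a third order operator $L=GK$, the product of a nonlocal operator of order one and a differential operator of order two. Energies built from integer powers of $L$ only reach $s\in\frac32\mathbb N$. We use arbitrary real powers. When $s$ is close to $\frac52$, the commutator of $L$ with the relevant vector fields is controlled only near the single pair of spaces $H^2\to H^{-1}$. A resolvent formula shows that this suffices for all the powers we need (Lemma \ref{lem frac}). One linear estimate then gives the energy bounds and the difference bounds, uniformly in $\alpha$.

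Rough solutions are obtained from smooth ones by the Bona--Smith argument \cite{BS} in its frequency envelope form \cite{IT,IPTT}. The nonexistence in Theorem \ref{thm syro} rests on the principle that an elliptic evolution forces extra regularity on its data; see \cite{Le,Me}.

\subsection{Structure of the paper}
\S\ref{sec pre} contains the elliptic and commutator estimates. In \S\ref{sec ref} the problem is reduced to a system on fixed domains, whose linear part is studied in \S\ref{sec lin}. The well-posedness statements are proved in \S\ref{sec non} and the ill-posedness statements in \S\ref{sec ill}.

\section{Preliminaries}\label{sec pre}

\subsection{Notation and standard estimates}
Until \S\ref{sec thr} we assume $s>\frac52$ and write
\[
m=s-\tfrac12>2 .
\]
Time intervals have length at most one. Implicit constants depend on the chart, the densities, the Sobolev indices and the bound $M$ in force, but not otherwise on $\alpha$. The pairing of $L^2(\Sigma)$ is $\ip\cdot\cdot$, the mean over $\Sigma$ is $\Pi_0$, and $\Pi=I-\Pi_0$. A vector field $X$ is identified with the derivation $X\cdot\nabla$, whose adjoint on $\Sigma$ is $X^*=-X-\Div X$.

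We use the tame product and composition estimates \cite[Ch.~2]{BCD}, and the rule
\begin{equation}\label{prod}
H^{a}\cdot H^{b}\subset H^c\qquad\text{if }c\le\min(a,b),\quad a+b\ge0,\quad a+b-c>\tfrac d2,
\end{equation}
with $d=2$ on $\Sigma$ and $d=3$ in $\Om_*^\pm$. In particular, $H^{m-1}(\Sigma)$ multiplies $H^\tau(\Sigma)$ for $|\tau|\le m-1$.

Let $\Pb$ be the $L^2$ projector, in each of $\Om_*^\pm$, onto solenoidal fields tangent to the boundary. Its kernel consists of the gradients, and it is bounded on $H^r$ for $r\ge0$. In any topology one has \cite{BB,CS}
\begin{equation}\label{divcurl}
\|\Pb V\|_r\lesssim\|\curl V\|_{r-1}+\|V\|_0,\qquad r\ge1 .
\end{equation}

Suppose that $W$ is tangent to $\pd\Om_*^\pm$ and $\|W(t)\|_s\le M$. The equation $\pd_tY+W\cdot\nabla Y=Q$ is uniquely solvable, and
\begin{equation}\label{transp}
\|Y(t)\|_r\le C_0e^{C(M)t}\Big(\|Y(0)\|_r+\int_0^t\|Q\|_r\Big),\qquad0\le r\le s,
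\end{equation}
with $C_0$ independent of $M$. For $r>s$ the same holds after adding $C(M)(\|Y(0)\|_s+\int_0^t\|Q\|_s)\int_0^t\|W\|_r$ to the right side. To see this, extend $W$, $Q$ and $Y(0)$ to the whole space, apply \cite[\S3.2]{BCD}, and note that the flow of $W$ preserves $\Om_*^\pm$.

\subsection{Elliptic estimates}
In the rest of this section we assume
\begin{equation}\label{gamM}
|\gamma|_{m+1}\le M,\qquad|\pd_yE\gamma|\le1-1/M .
\end{equation}
Put $J=\det D\Phi=1+\pd_yE\gamma$ and $A=J\,D\Phi^{-1}D\Phi^{-T}$. The matrix $A$ is symmetric, uniformly positive and bounded in $H^s$. In $\Om^+_*$ or $\Om^-_*$, consider
\begin{equation}\label{ell}
\Div(A\nabla\phi+Q)=0,\qquad(A\nabla\phi+Q)\cdot\tilde n=0\ \text{ on }\pd\Om,
\end{equation}
and put $f=\phi|_\Sigma$ and $g=(A\nabla\phi+Q)^y|_\Sigma$.

\begin{lem}\label{lem ell}
Let $0\le r\le s$. If $f$ is prescribed, then $\|\nabla\phi\|_r+|g|_{r-1/2}\lesssim\|Q\|_r+|f|_{r+1/2}$. If $g$ is prescribed with $\Pi_0g=0$, then $\|\nabla\phi\|_r\lesssim\|Q\|_r+|g|_{r-1/2}$. For $s<r\le s+1$, both estimates hold with $\|A\|_r\|\nabla\phi\|_s$ added on the right.
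\end{lem}
\begin{proof}
Since $A$ is Lipschitz, the cases $r=0,1$ are classical, and interpolation gives $0\le r\le1$. For a vector field $X$ tangent to the boundary, set
\[
\mathcal L_XQ=XQ-(DX)Q+Q\Div X,\qquad\mathcal L_XA=XA-(DX)A-A(DX)^T+A\Div X .
\]
The operator $\mathcal L_X$ preserves solenoidal fields, it changes a boundary flux $g$ into $\Div(gX)$, and
\begin{equation}\label{Lie}
\mathcal L_X(A\nabla\phi+Q)=A\nabla(X\phi)+(\mathcal L_XA)\nabla\phi+\mathcal L_XQ .
\end{equation}
Thus $X\phi$ solves a problem of the form \eqref{ell}. Take $X$ smooth and apply the estimate of order $r-1$. The norm $\|(\mathcal L_XA)\nabla\phi\|_{r-1}$ is at most $C\|\nabla\phi\|_{r-1}$ if $r\le s$, and at most $C\|A\|_r\|\nabla\phi\|_s$ if $s<r\le s+1$. The second normal derivative of $\phi$ is recovered from the equation, and $g$ from the trace theorem. The lemma follows by induction.
\end{proof}

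When $f$ is prescribed and $r\ge1$, a scalar source in $H^{r-1}$ and a flux in $H^{r-1/2}(\pd\Om)$ are also allowed. They can be absorbed in $Q$ by solving a mixed problem for the Euclidean Laplacian.

\subsection{Dirichlet--Neumann operators}
Let $\phi_\pm$ solve \eqref{ell} in $\Om_*^\pm$ with $Q=0$ and trace $f$, and define
\[
G_\pm f=\pm(A\nabla\phi_\pm)^y|_\Sigma+\Pi_0f,\qquad\DD=G_--G_+,\qquad\bar G=\rho_+G_-+\rho_-G_+ .
\]
The operators $G_\pm$ are symmetric, they commute with $\Pi$, and $\ip{G_\pm f}f\approx|f|_{1/2}^2$. Set
\begin{equation}\label{defG}
G=(\rho_+G_+^{-1}+\rho_-G_-^{-1})^{-1}=G_-\bar G^{-1}G_+=G_+\bar G^{-1}G_- .
\end{equation}
Then $\ip{G^{-1}f}f\approx|f|^2_{-1/2}$. A dot denotes the derivative with respect to $\gamma$ in the direction $\dot\gamma$.

\begin{lem}\label{lem DN}
Let $S$ be one of $G_+,G_-,\bar G,G$.
\begin{enumerate}
\item[(a)] $S:H^\tau\to H^{\tau-1}$ is an isomorphism for $-m\le\tau\le m+1$.
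\item[(b)] $|\dot Sf|_{\tau-1}\lesssim|\dot\gamma|_{\tau_1}|f|_{\tau_2}$ if $\tau_1,\tau_2\in[\tau,m+1]$, $\tau\ge\frac12$ and $\tau_1+\tau_2>\tau+2$.
\item[(c)] $|[X,S]f|_{\tau-1}+|\dot Sf|_{\tau-1}\lesssim(|X|_m+|\dot\gamma|_m)|f|_\tau$ for $2-m\le\tau\le m$.
\item[(d)] $|\DD f|_\tau\lesssim|f|_\tau$ for $0\le\tau\le m$, and $|\DD f|_\tau\lesssim|f|_\tau+|\gamma|_{\tau+1}|f|_m$ for $m\le\tau\le m+\frac12$.
\end{enumerate}
\end{lem}
Estimates of type (c) and (d) appear in \cite{SZ1} and, for graphs, in \cite{SWZ}. We give a proof because the exact ranges matter.

\begin{proof}
First let $S=G_\pm$. For $\tau\ge\frac12$, (a) is Lemma \ref{lem ell}, and the other values follow by duality. The function $\dot\phi$ solves \eqref{ell} with $Q=\dot A\nabla\phi$ and zero trace. Since $\|\dot A\|_{\tau_1-1/2}\lesssim|\dot\gamma|_{\tau_1}$, (b) follows from \eqref{prod}. Taking $\tau_1=m$, $\tau_2=\tau$ and using duality gives the bound for $\dot S$ in (c).

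Extend $X$ to an $H^s$ field tangent to the boundary. Then $\mathcal L_XA\in H^{s-1}$. By \eqref{Lie} and Lemma \ref{lem ell}, $X^*S+SX$ maps $H^\tau$ to $H^{\tau-1}$ for $\frac12\le\tau\le m$. This operator is symmetric, so the same holds for $1-m\le\tau\le m$. Now (c) follows from $[X,S]=-(X^*S+SX)-(\Div X)S$.

For (d), let $\NN_\pm$ be the usual Dirichlet--Neumann operators on $L^2(\Gamma)$. Then $\DD$ is $\NN_--\NN_+$ multiplied by the area density of $\Gamma$. The surface $\Gamma$ is $C^2$, so its normal has a Lipschitz extension $V$ that vanishes near $\pd\Om$. For the harmonic extensions $\phi,\phi'$ of $f,f'$ to one side, integrate the Rellich identity
\[
\Div\big((V\phi)\nabla\phi'+(V\phi')\nabla\phi-(\nabla\phi\cdot\nabla\phi')V\big)=O\big(|\nabla\phi|\,|\nabla\phi'|\big).
\]
Subtracting the results for the two sides cancels the tangential derivatives. With inner products in $L^2(\Gamma)$, we obtain
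\[
|(\NN_+f,\NN_+f')-(\NN_-f,\NN_-f')|\lesssim(\NN_+f,f)^{1/2}(\NN_-f',f')^{1/2}.
\]
For $f_t=e^{-t\NN_+}f$ and $f'_t=e^{-t\NN_-}f'$,
\[
-\frac d{dt}\big((\NN_+-\NN_-)f_t,f_t'\big)=(\NN_+f_t,\NN_+f'_t)-(\NN_-f_t,\NN_-f'_t).
\]
Integrate over $t>0$ and use $\int_0^\infty(\NN_+f_t,f_t)\,dt\le\frac12\|f\|_{L^2}^2$ and its analogue for $f'$. This proves (d) for $\tau=0$.

For smooth $X$ we have $X\DD f=\DD Xf+[X,G_-]f-[X,G_+]f$. By (c), the bound at level $\tau-1$ implies the bound at level $\tau$ when $1\le\tau\le m$. Together with interpolation this gives $0\le\tau\le m$. For $m\le\tau\le m+\frac12$, estimate the commutators instead by \eqref{Lie} and
\[
\|(\mathcal L_XA)\nabla\phi\|_{\tau-\frac12}\lesssim\|\nabla\phi\|_{\tau-\frac12}+\|A\|_{\tau+\frac12}\|\nabla\phi\|_{m-\frac12}.
\]

Finally, $\bar G=(\rho_++\rho_-)G_++\rho_+\DD$ is an isomorphism for $\tau=\frac12$ by positivity. By (d) and bootstrapping it is one for $\frac12\le\tau\le m+1$, and duality gives the rest of (a). The remaining claims follow from \eqref{defG} and the Leibniz rule.
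\end{proof}

\subsection{The mean curvature}
Let $\sfa$ be a symmetric tensor on $\Sigma$ with $|\sfa|_m\le M$ and $\sfa\ge1/M$, and put
\[
K=1-\Div(\sfa\nabla).
\]
The arguments above apply to $K$ on the closed surface $\Sigma$. They show that $K:H^\tau\to H^{\tau-2}$ is an isomorphism for $1-m\le\tau\le m+1$. Also, $X^*K+KX$ equals $\Div((\mathcal L_X\sfa)\nabla)-\Div X$, with $\mathcal L_X\sfa\in H^{m-1}$. Hence
\begin{equation}\label{commK}
|[X,K]f|_{\tau-2}+|\dot Kf|_{\tau-2}\lesssim(|X|_m+|\dot\sfa|_{m-1})|f|_\tau,\qquad3-m\le\tau\le m .
\end{equation}

Put $\psi=y-\gamma(x')$. The area of $\Gamma$ is $\int_\Sigma|\nabla\psi|\,d\Sigma$, and the integrand is a smooth function of $(x',\gamma,\nabla\gamma)$ with positive Hessian in $\nabla\gamma$. The first variation of the area is $\kappa=\kappa(\gamma)$. The second variation is
\begin{equation}\label{dkappa}
d\kappa(\gamma)=K+\sfc,
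\end{equation}
where $\sfa=\sfa(x',\gamma,\nabla\gamma)$ is that Hessian, and the function $\sfc$ is affine in $\nabla^2\gamma$ with coefficients smooth in $(x',\gamma,\nabla\gamma)$. For smooth $X$, the difference $X\kappa-KX\gamma$ is bounded in $H^{m-1}$. Therefore
\begin{equation}\label{kapreg}
\begin{aligned}
1+|\gamma|_\tau&\approx1+|\kappa|_{\tau-2},&&m+1\le\tau\le m+2,\\
|f|_\tau&\approx|d\kappa(\gamma)f|_{\tau-2}+|f|_m,&&m\le\tau\le m+1 .
\end{aligned}
\end{equation}

\subsection{Commutator estimates for fractional powers}
In this subsection $\gamma$ and $\sfa$ are smooth and unrelated, but the constants depend only on the bounds above. The operator
\[
L=GK
\]
is positive and self-adjoint on $H^{-1/2}$ for the inner product $(f,g)_*=\ip{G^{-1}f}g$, because $(Lf,g)_*=\ip{Kf}g$. Its real powers preserve $C^\infty(\Sigma)$. Let $B$ be either a smooth vector field with $|B|_m\le1$, or $\pd_t$ for a family of coefficients with $|\pd_t\gamma|_m+|\pd_t\sfa|_{m-1}\le1$.

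\begin{lem}\label{lem frac}
Let $\tau_1,\tau_2\in(1-m,m)$ and $\vartheta=(\tau_1-\tau_2)/3$. Then
\[
|L^\vartheta f|_{\tau_2}\approx|f|_{\tau_1},\qquad|[B,L^\vartheta]f|_{\tau_2}\lesssim|f|_{\tau_1}.
\]
\end{lem}
\begin{proof}
Write $q(\tau)=(\tau+\frac12)/3$. We claim that
\begin{equation}\label{scale}
\|L^{q(\tau)}f\|_*\approx|f|_\tau,\qquad1-m\le\tau\le m .
\end{equation}
The map $L:H^\tau\to H^{\tau-3}$ is an isomorphism for $2-m\le\tau\le m+1$. So \eqref{scale} holds for $\tau=-\frac12$ and $\tau=\frac52$, and between them by interpolation. The other values are reached by applying $L$ or $L^{-1}$. This proves the first assertion.

By Lemma \ref{lem DN}(c) and \eqref{commK}, the operator $[B,L]=[B,G]K+G[B,K]$ maps $H^{\tau_0}$ to $H^{\tau_0-3}$ for $4-m\le\tau_0\le m$. This interval is nonempty because $m>2$.

By the Leibniz rule we may assume $0<|\vartheta|<1$. We can then choose $\tau_0\in[4-m,m]$ with $\tau_1,\tau_2\in(\tau_0-3,\tau_0)$. Put $q_i=q(\tau_i)$ and $R_\zeta=(\zeta+L)^{-1}$. The integral formula for fractional powers gives
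\[
[B,L^\vartheta]=\frac{\sin\pi\vartheta}\pi\int_0^\infty\zeta^\vartheta R_\zeta[B,L]R_\zeta\,d\zeta .
\]
With \eqref{scale}, it follows that
\[
|([B,L^\vartheta]f,g)_*|\lesssim\int_0^\infty\zeta^\vartheta\|L^{q_0}R_\zeta f\|_*\|L^{1-q_0}R_\zeta g\|_*\,d\zeta .
\]
For $0<a<1$, the spectral theorem gives $\int_0^\infty\zeta^{2a-1}\|R_\zeta w\|_*^2\,d\zeta=C_a\|L^{a-1}w\|_*^2$. The numbers $a_1=q_1-q_0+1$ and $a_2=q_0-q_2$ lie in $(0,1)$, and $a_1+a_2-1=\vartheta$. By the Cauchy--Schwarz inequality, the last integral is at most $C\|L^{q_1}f\|_*\|L^{-q_2}g\|_*$. Duality and \eqref{scale} complete the proof.
\end{proof}

\section{Reformulation of the Problem}\label{sec ref}

\subsection{Transformation of the velocity and magnetic fields}
For $e=\pm1$, put $z^e=v+eh$ and $D^e=\pd_t+z^e\cdot\nabla$. In these Els\"asser variables, (MHD) becomes
\begin{equation}\label{els}
D^{-e}z^e=-\rho_\pm^{-1}\nabla p,\qquad\Div z^e=0 .
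\end{equation}
Let $\theta=\pd_t\gamma$. The kinematic conditions say that $z_\pm^e\cdot\nabla\psi=\theta$ on $\Gamma$. For a state at a fixed time, we use this identity to define $\theta$. Set
\[
Z^e=z^e\circ\Phi,\qquad U^e=D\Phi^TZ^e,\qquad Y^e=\Pb U^e .
\]
By Piola's identity, the constraints on $z^e$ are equivalent to
\begin{equation}\label{constr}
\Div(AU^e)=0,\qquad(AU^e)^y=\theta\ \text{ on }\Sigma,\qquad AU^e\cdot\tilde n=0\ \text{ on }\pd\Om .
\end{equation}
In particular, $\Pi_0\theta=0$.

Our unknown is $u=(\gamma,\theta,Y)$, where $Y$ is the pair of the $Y^e$. It belongs to the linear space $\HH^r_\alpha$ with norm
\[
\|u\|_{r,\alpha}=|\gamma|_{r+\frac12}+\alpha|\gamma|_{r+1}+|\theta|_{r-\frac12}+\|Y\|_r .
\]
Conversely, take any $u\in\HH^s_\alpha$ with $\|\pd_yE\gamma\|_{L^\infty}<1$. Define $U^e=\Pb Y^e+\nabla\phi^e$, where $\phi^e$ solves the Neumann problem \eqref{constr} with $\Pi\theta$ in place of $\theta$, and put $Z^e=D\Phi^{-T}U^e$. This associates a state to each $u$. It is a bijection between the states and those $u$ for which
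\begin{equation}\label{lincon}
\Pi_0\theta=0,\qquad\Pb Y=Y .
\end{equation}

\subsection{Evolution in the bulk}
The field
\[
W^e=J^{-1}\big(AU^e-(E\Pi\theta)\pd_y\big)
\]
is tangent to $\pd\Om_*^\pm$. Let $u(t)$ satisfy \eqref{lincon} and $\pd_t\gamma=\theta$. Then $W^e=D\Phi^{-1}(Z^e-\pd_t\Phi)$, so $D^e$ pulls back to $\pd_t+W^e\cdot\nabla$, and this operator sends $\Phi$ to $Z^e$. Differentiating $U^e=Z_k^e\nabla\Phi_k$, we find
\[
D\Phi^T\big((D^{-e}z^e)\circ\Phi\big)=\pd_tU^e+W^{-e}\cdot\nabla U^e+U_k^e\nabla W_k^{-e}-Z_k^e\nabla Z_k^{-e}.
\]
The part $\nabla\phi^e$ of $U^e$ contributes the gradient of $\pd_t\phi^e+W^{-e}\cdot\nabla\phi^e$. Hence $D^{-e}z^e$ is a gradient if and only if
\begin{equation}\label{Yeq}
\pd_tY^e+W^{-e}\cdot\nabla Y^e=\QQ^e,
\end{equation}
where
\[
\QQ^e=\Pb\big(Z_k^e\nabla Z_k^{-e}-(\Pb Y^e)_k\nabla W_k^{-e}\big)+(I-\Pb)\big(W^{-e}\cdot\nabla\Pb Y^e\big).
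\]

\subsection{Evolution of the interface}
Both $D^e$ are tangent to the moving interface, so $D^{-e}D^e\psi=0$ on it, from either side. This reads
\begin{equation}\label{normal}
(D^{-e}z^e)_\pm\cdot\nabla\psi=\pd_t\theta+T_\pm,\qquad T_\pm=2v_\pm'\cdot\nabla\theta-\nabla^2\psi(z_\pm^e,z_\pm^{-e}).
\end{equation}
Note that $T_\pm$ does not depend on $e$, and that
\[
T_\pm=2v'_\pm\cdot\nabla\theta+(v_\pm'\otimes v_\pm'-h_\pm'\otimes h_\pm'):\nabla^2\gamma+\ell(x',\gamma,\nabla\gamma,Z_\pm)
\]
with a smooth function $\ell$. Let $\pi_\pm$ solve
\[
-\Delta\pi_\pm=\tr(\nabla z^e\nabla z^{-e})\ \text{ in }\Om^\pm_t,\qquad\pi_\pm=0\ \text{ on }\Gamma_t,\qquad\pd_{\tilde n}\pi_\pm=(z^{-e}\cdot\nabla\tilde n)\cdot z^e\ \text{ on }\pd\Om .
\]
These functions do not depend on $e$ either. Put $R_\pm=T_\pm+\nabla\pi_\pm\cdot\nabla\psi$, viewed as functions on $\Sigma$.

Suppose that \eqref{els} holds with some $p$, and let $\mathfrak p_\pm$ be the traces of $p$ on $\Gamma_t$. Then $p_\pm-\rho_\pm\pi_\pm$ is harmonic with zero flux on $\pd\Om$. So \eqref{normal} gives
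\[
\pd_t\theta+R_\pm=\mp\rho_\pm^{-1}G_\pm\Pi\mathfrak p_\pm .
\]
Apply $\rho_\pm G_\pm^{-1}$, add the two equations, and apply $G$. By \eqref{defG}, $G(G_+^{-1}-G_-^{-1})=\DD\bar G^{-1}$. With $\bar R=\lambda_+R_++\lambda_-R_-$, we obtain
\begin{equation}\label{jumpid}
\pd_t\theta+\bar R+\rho_+\lambda_-\DD\bar G^{-1}\jump R=-G\Pi\jump{\mathfrak p}.
\end{equation}
Thus $\jump p-\alpha^2\kappa$ is constant on $\Gamma_t$ if and only if
\begin{equation}\label{theq}
\pd_t\theta+\Pi\big(\bar R+\rho_+\lambda_-\DD\bar G^{-1}\jump R+\alpha^2G\kappa\big)=0 .
\end{equation}

To display the principal part, put
\begin{gather*}
b=\lambda_+v_+'+\lambda_-v_-',\qquad\Sy=\lambda_+h_+'\otimes h_+'+\lambda_-h_-'\otimes h_-'-\lambda_+\lambda_-\jump{v'}\otimes\jump{v'},\\
\Box=\pd_t^2+2b\cdot\nabla\pd_t+(b\otimes b-\Sy):\nabla^2,\qquad R^0=2b\cdot\nabla\theta+(b\otimes b-\Sy):\nabla^2\gamma .
\end{gather*}
The tensor $\Sy$ is the image of the form in \eqref{Ups} under the isomorphism $\mathrm T\Gamma\to\mathrm T\Sigma$. Positive lower bounds for $\Sy$ and for $\Upsilon$ are therefore equivalent. The difference $\bar R-R^0$ is the weighted mean of $\ell+\nabla\pi_\pm\cdot\nabla\psi$. Equation \eqref{theq} becomes
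\begin{equation}\label{gameq}
\Box\gamma+\alpha^2G\kappa=F,\qquad\pd_t\gamma=\theta,
\end{equation}
where
\[
F=\Pi_0(R^0+\alpha^2G\kappa)-\Pi\big(\bar R-R^0+\rho_+\lambda_-\DD\bar G^{-1}\jump R\big).
\]
We call \eqref{Yeq}, \eqref{gameq} the \emph{reduced system}. Its coefficients are defined whether or not \eqref{lincon} holds.

\subsection{Estimates of the nonlinear terms}
\begin{lem}\label{lem non}
Assume \eqref{gamM} and $\|u\|_{s,0}\le M$. Let $s\le s'\le s+\frac12$ and $1\le r\le s-1$, and let a dot denote the derivative in the direction $\dot u$. Then
\begin{align}
\|(Z,W,\QQ)\|_{s'}+|(b,\Sy,F)|_{s'-\frac12}&\lesssim1+\|u\|_{s',0},\label{tame}\\
\|(\dot Z,\dot W,\dot\QQ)\|_r+|(\dot b,\dot\Sy,\dot F)|_{r-\frac12}&\lesssim\|\dot u\|_{r,0}.\label{lip}
\end{align}
The bound for $\dot Z$ also holds for $r=s$.
\end{lem}
\begin{proof}
We have $\|A\|_{s'}\lesssim1+|\gamma|_{s'+1/2}$ and $\|\dot A\|_r\lesssim|\dot\gamma|_{r+1/2}$ for $r\le s$, and likewise for $D\Phi^{\pm1}$. Apply Lemma \ref{lem ell} to $\phi^e$ with $Q=A\Pb Y^e$, and to $\dot\phi^e$ with $Q=A\Pb\dot Y^e+\dot AU^e$. This gives the bounds for $U$, and then for $Z$, $W$, $b$ and $\Sy$.

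For $\QQ$, use \eqref{divcurl} and $\curl(f\nabla g)=\nabla f\times\nabla g$. If $V=\Pb Y^e$ and $W=W^{-e}$, then $(I-\Pb)(W\cdot\nabla V)=\nabla q$, where
\[
\Delta q=\pd_iW_k\pd_kV_i,\qquad\pd_\nu q=-V\cdot(W\cdot\nabla\nu),
\]
and $\nu$ is the smooth normal of $\pd\Om_*^\pm$. So both bilinear expressions in $\QQ$ map $H^r\times H^s$ and $H^s\times H^r$ to $H^r$, and they obey tame bounds in $H^{s'}$. This proves the claims for $\QQ$.

The source in the equation for $\pi\circ\Phi$ is a product of first derivatives of $Z$. By Lemma \ref{lem ell}, $\nabla(\pi\circ\Phi)$ satisfies the same two estimates as $Z$. Hence $\bar R-R^0$ satisfies the same estimates as $b$. By \eqref{prod},
\[
|R_\pm|_{s'-\frac32}\lesssim1+\|u\|_{s',0},\qquad|\dot R_\pm|_{r-\frac32}\lesssim\|\dot u\|_{r,0},
\]
and the same holds for $R^0$.

Put $w=\bar G^{-1}\jump R$. By Lemma \ref{lem DN}(a), $|w|_m\lesssim1$ and $|w|_{s'-1/2}\lesssim1+\|u\|_{s',0}$. Lemma \ref{lem DN}(d) then gives \eqref{tame} for $\DD w$. Since $r+\frac12\le m$, Lemma \ref{lem DN}(b) gives $|\dot G_\pm w|_{r-1/2}\lesssim|\dot\gamma|_{r+1/2}$. It follows that $|\dot w|_{r-1/2}\lesssim\|\dot u\|_{r,0}$, and that $\dot\DD w+\DD\dot w$ satisfies \eqref{lip}. The mean values $\Pi_0R^0$ and $\Pi_0G\kappa=\Pi_0\kappa/(\rho_++\rho_-)$ satisfy both bounds.
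\end{proof}

The conditions on $u$ in the lemma define a convex set, so \eqref{lip} gives Lipschitz estimates. In particular, on bounded sets $d_{s,\alpha}$ and $d_{1,0}$ are equivalent to the distances of $\HH^s_\alpha$ and $\HH^1_0$. From now on we identify states with the corresponding $u$ and define $\BB^s_\alpha(M)$ with the norm $\|u\|_{s,\alpha}$. This only changes the value of $M$.

Let $\mathcal Z$ be the space $H^{m-1}+\alpha H^{m-3/2}$, with norm
\[
|c|_{\mathcal Z}=\inf\{|c_1|_{m-1}+|c_2|_{m-\frac32}:c=c_1+\alpha c_2\}.
\]
Let $u$ solve the reduced system with \eqref{gamM} and $\|u\|_{s,\alpha}\le M$. Then $\alpha|G\kappa|_{m-3/2}\lesssim1$, so $\pd_tu=u_1+\alpha u_2$ with $u_1$ bounded in $\HH^{s-1}_0$ and $u_2$ bounded in $\HH^{s-3/2}_0$. By \eqref{lip} with $r=s-1$ and $r=s-\frac32$,
\begin{equation}\label{dt}
\|\pd_tu\|_{s-\frac32,\alpha}+\|\pd_tZ\|_{s-\frac32}+|\pd_t(b,\Sy)|_{\mathcal Z}\lesssim1 .
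\end{equation}

\subsection{Equivalence with the original problem}
\begin{prop}\label{prop equiv}
The solutions of class $H^s$ of (MHD)--(BC) correspond exactly to the solutions $u\in L^\infty_t\HH^s_\alpha$ of the reduced system with $\sup|\pd_yE\gamma|<1$ whose data satisfy \eqref{lincon}.
\end{prop}
\begin{proof}
The computations above are valid when $Z\in L^\infty_tH^s$ and $\pd_tZ\in L^\infty_tH^1$. They show that a solution of class $H^s$ solves the reduced system.

Conversely, let $u$ solve the reduced system. By \eqref{theq}, $\Pi_0\theta$ is constant in time. By \eqref{Yeq}, the field $V=(I-\Pb)Y^e$ satisfies $\pd_tV+(I-\Pb)(W^{-e}\cdot\nabla V)=0$, and an $L^2$ estimate gives $V=0$. Thus \eqref{lincon} persists, and $\pd_tZ\in L^\infty_tH^1$ by \eqref{dt}.

Now \eqref{Yeq} gives $D^{-e}z^e=-\nabla q^e$ in each phase, with $q^e\in H^2$. The Laplacian of $q^e$ and its normal derivative on $\pd\Om$ do not depend on $e$. By \eqref{normal}, neither does its normal derivative on $\Gamma_t$. Since $\Om_t^\pm$ are connected, $\nabla q^e$ is independent of $e$. So \eqref{els} holds with $p=\rho_\pm q^e$. By \eqref{jumpid} and \eqref{theq}, $\jump p-\alpha^2\kappa$ depends only on $t$, and we subtract it from $p_+$.
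\end{proof}

\subsection{Evolution of the mean curvature}
Following \cite{SZ2,LX}, put $\varkappa=\kappa+a\gamma$ for a constant $a\ge0$. Let $K_a=K+\sfc+a$, with $K$ and $\sfc$ as in \eqref{dkappa}. For any curve $u(t)$ with $\pd_t\gamma=\theta$, we have $\pd_t\varkappa=K_a\theta$ and
\begin{equation}\label{kapeq}
\Box\varkappa+\alpha^2KG\varkappa-F_a=K_a\big(\Box\gamma+\alpha^2G\kappa-F\big),
\end{equation}
where
\[
F_a=\mathcal C+K_aF+a\alpha^2K_aG\gamma-\alpha^2(\sfc+a)G\varkappa,\qquad\mathcal C=\Box\kappa-d\kappa(\gamma)\Box\gamma .
\]
The terms containing $\pd_t\theta$, $\nabla^3\theta$ and $\nabla^4\gamma$ cancel in $\mathcal C$. So, with $\omega=(\gamma,\nabla\gamma,\theta,b,\Sy)$,
\[
\mathcal C=P_1(\nabla\omega)\nabla^2\omega+P_0(\nabla\omega),
\]
where $P_0,P_1$ are polynomials with coefficients smooth in $(x',\omega)$. In particular, $F_a$ is a function of $u$ alone. In the setting of Lemma \ref{lem non}, $\nabla\omega$ is bounded in the algebra $H^{m-1}$, which multiplies $H^{s'-5/2}$. Therefore
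\begin{equation}\label{Fa}
|F_0|_{s'-\frac52}\lesssim1+\|u\|_{s',0},\qquad|F_a|_{s-\frac52}\le C(M,a).
\end{equation}

\section{Linear Systems}\label{sec lin}

In this section $\gamma,\sfa,b,\Sy$ are unrelated coefficients on $[0,T]\times\Sigma$, and they define $G$, $K$ and $\Box$. We make two assumptions, uniformly in $t$.
\begin{enumerate}
\item[(H1)] The bounds \eqref{gamM}, $|(\sfa,b,\Sy)|_m\le M$ and $\sfa\ge1/M$ hold. Moreover, $\Sy\ge1/M$ or $\alpha\ge1/M$.
\item[(H2)] $|\pd_t\gamma|_m+|\pd_t\sfa|_{m-1}+|\pd_t(b,\Sy)|_{\mathcal Z}+\alpha|\gamma|_{m+3/2}+\alpha|\sfa|_{m+1/2}\le M'$.
\end{enumerate}
Let $\mathcal L$ be either $GK$ or $KG$, and consider
\begin{equation}\label{lin}
\Box f+\alpha^2\mathcal Lf=\mathfrak g .
\end{equation}
We measure solutions by
\[
[f]_\sigma=|f|_{\sigma+1}+\alpha|f|_{\sigma+\frac32}+|\pd_tf|_\sigma .
\]

\begin{prop}\label{prop lin}
Let $0\le\sigma<m-\frac32$ and $\mathfrak g\in L^1_tH^\sigma$.
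\begin{enumerate}
\item[(i)] Every solution of \eqref{lin} for which $[f]_{\sigma+3/2}$ is bounded satisfies
\begin{equation}\label{linest}
[f]_\sigma(t)\le C_0e^{C_1t}\Big([f]_\sigma(0)+\int_0^t|\mathfrak g|_\sigma\Big),
\end{equation}
where $C_0=C_0(M)$ and $C_1=C_1(M,M')$ are independent of $\alpha$.
\item[(ii)] If $\sigma\ge\frac32$ and the data satisfy $[f]_\sigma(0)<\infty$, there is a unique solution for which $[f]_\sigma$ is bounded, and it satisfies \eqref{linest}.
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1 and 2, the coefficients and $f$ are smooth. We prove \eqref{linest} there in the larger range $2-m<\sigma<m-\frac32$.

\emph{Step 1: reduction to $\sigma=-\frac12$.} Choose finitely many smooth vector fields $e_i$ such that $\sum e_i\otimes e_i$ is the inverse metric of $\Sigma$. Let $\beta=0$ if $\Sy\ge1/M$. Otherwise choose $\beta=\beta(M)$ with $\Sy+\beta\ge1$. Let $X_i$ run over the fields $(\Sy+\beta)^{1/2}e_i$, with sign $\epsilon_i=1$, and the fields $\beta^{1/2}e_i$, with sign $\epsilon_i=-1$. Then
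\[
\Sy=\sum\epsilon_iX_i\otimes X_i,\qquad|X_i|_m+|\pd_tX_i|_{\mathcal Z}\lesssim1 .
\]
With $B=\pd_t+b\cdot\nabla$ and $g=Bf$, equation \eqref{lin} becomes
\[
Bg=\sum\epsilon_iX_i^2f-\alpha^2\mathcal Lf+\mathfrak g+c\cdot\nabla f,\qquad|c|_{\mathcal Z}\lesssim1 .
\]
By \eqref{prod},
\begin{equation}\label{Zprod}
|c\cdot\nabla f|_\tau\lesssim|c|_{\mathcal Z}\big(|f|_{\tau+1}+\alpha|f|_{\tau+\frac32}\big),\qquad1-m<\tau\le m-\tfrac32 .
\end{equation}

Define
\[
P=L^{(\sigma+1/2)/3}\quad\text{if }\mathcal L=GK,\qquad\qquad P=L^{(\sigma-1/2)/3}G\quad\text{if }\mathcal L=KG .
\]
In both cases $P\mathcal L=LP$. Let $0\le\tau\le\frac32$. By Lemmas \ref{lem DN} and \ref{lem frac}, $P:H^{\sigma+\tau}\to H^{\tau-1/2}$ is an isomorphism, and $[B,P]$ and $[X_i,P]$ are bounded between the same spaces. Note also that $[P,X_i^2]=[P,X_i]X_i+X_i[P,X_i]$. So $\tilde f=Pf$ and $\tilde g=Pg$ satisfy
\begin{equation}\label{base}
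B\tilde f=\tilde g+r_1,\qquad B\tilde g=\sum\epsilon_iX_i^2\tilde f-\alpha^2GK\tilde f+r_2,
\end{equation}
with
\[
|r_1|_{\frac12}+\alpha|r_1|_1+|r_2|_{-\frac12}\lesssim[f]_\sigma+|\mathfrak g|_\sigma .
\]
The contribution of $\mathfrak g$ is $P\mathfrak g$, and its bound depends only on $M$.

\emph{Step 2: the energy.} Set
\[
\mathcal E=\|\tilde g\|_*^2+\alpha^2\ip{K\tilde f}{\tilde f}+\sum\epsilon_i\|X_i\tilde f\|_*^2+\beta'\|\tilde f\|_*^2 .
\]
The terms with $\epsilon_i=1$ control $|\nabla\tilde f|_{-1/2}^2$. Terms with $\epsilon_i=-1$ are nonzero only if $\alpha\ge1/M$. In that case they are absorbed by interpolation between $\alpha^2|\tilde f|_1^2$ and $\beta'|\tilde f|_{-1/2}^2$. So for $\beta'=\beta'(M)$ large, $\mathcal E\approx[f]_\sigma^2$, with constants depending only on $M$.

For a symmetric operator $S$,
\[
\frac d{dt}\ip{Sw}w=2\ip{Sw}{Bw}+\ip{([B,S]+(\Div b)S)w}w .
\]
By Lemma \ref{lem DN}(c) and \eqref{commK}, the last term is $O(|w|_{-1/2}^2)$ for $S=G^{-1}$ and $O(|w|_1^2)$ for $S=K$. The commutator $[B,X_i]$ is a vector field bounded in $\mathcal Z$, so \eqref{Zprod} applies to it with $\tau=-\frac12$. Using \eqref{base}, we obtain
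\begin{align*}
\frac12\frac{d\mathcal E}{dt}&=-\alpha^2(GK\tilde f,\tilde g)_*+\alpha^2\ip{K\tilde f}{\tilde g}+\sum\epsilon_i\ip{(G^{-1}X_i+X_i^*G^{-1})X_i\tilde f}{\tilde g}\\
&\qquad+O\big(\mathcal E+\mathcal E^{1/2}|\mathfrak g|_\sigma\big).
\end{align*}
The first two terms cancel. The operator $G^{-1}X_i+X_i^*G^{-1}=[G^{-1},X_i]-(\Div X_i)G^{-1}$ maps $H^{-1/2}$ to $H^{1/2}$, so the sum is $O(\mathcal E)$. Gronwall's inequality gives \eqref{linest}.

\emph{Step 3: proof of (i).} Mollify the coefficients in $(t,x')$. This preserves (H1) and (H2), up to enlarging $M$ and $M'$. If $\alpha>0$, the last two terms of (H2) allow us to use Lemma \ref{lem DN}(a),(b) with $m+\frac12$ in place of $m$. As $\sigma+3<m+\frac32$, the operator $\mathcal L:H^{\sigma+3}\to H^\sigma$ is bounded and depends continuously on the coefficients. In particular $\pd_t^2f\in L^1_tH^\sigma$. If we also mollify $f$, the left side of \eqref{lin} converges in $L^1_tH^\sigma$, and \eqref{linest} passes to the limit.

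\emph{Step 4: proof of (ii).} Uniqueness follows from (i) with $\sigma-\frac32$ in place of $\sigma$. For existence, first let the coefficients be smooth. Then $m$ is arbitrary, so Steps 1 and 2 give \eqref{linest} for every real $\sigma$, in both directions of time. The adjoint of $\Box+\alpha^2KG$ is $\Box+\alpha^2GK$ plus a smooth first order differential operator, and vice versa. It therefore satisfies the same estimates. The Hahn--Banach argument of \cite[\S23.1]{Ho} gives a smooth solution for smooth data and smooth $\mathfrak g$. In general, mollify the coefficients, the data and $\mathfrak g$, and take a weak limit using \eqref{linest}.
\end{proof}

\section{Nonlinear Problems}\label{sec non}

\subsection{Existence of regular solutions}
\begin{prop}\label{prop exist}
Let $N\ge6$ and $u_0\in\BB^N_\alpha(M)$. Then the reduced system has a solution $u\in L^\infty([0,T];\HH^N_\alpha)$ with datum $u_0$, for some $T>0$.
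\end{prop}
\begin{proof}
In this proof, constants may depend on $u_0$ and $\alpha$. Take $s=N-\frac14$ and $\sigma=N-\frac52$, so that $\sigma=m-\frac74$. Let $\nu=\frac32$ if $\alpha>0$, and $\nu=1$ if $\alpha=0$.

Choose $a$ so large that $K_a$ is positive at $\gamma_0$. By the inverse function theorem, $\gamma\mapsto\varkappa$ is a diffeomorphism from a neighborhood of $\gamma_0$ in $H^{m+1}$ onto an open subset of $H^{m-1}$. We shrink the neighborhood so that $K_a$ is uniformly positive on it. Let $\varkappa_0$ and $\varkappa_1=K_a\theta_0$ be the values given by $u_0$.

Let $\mathfrak X$ be the set of pairs $(\varkappa,Y)$ on $[0,T]$ with $(\varkappa,\pd_t\varkappa,Y)(0)=(\varkappa_0,\varkappa_1,Y_0)$ and
\[
[\varkappa]_\sigma+\|Y\|_N\le M_1,\qquad|\pd_t^2\varkappa|_{\sigma-\nu}+\|\pd_tY\|_{N-1}\le M_2 .
\]
For large $M_1$ and $M_2$ it contains the solution of $\pd_t^2\varkappa+\Lambda^{2\nu}\varkappa=0$, $\pd_tY=0$. It is convex. It is compact for the uniform convergence of $(\varkappa,\pd_t\varkappa,Y)$ in $H^{m-1}\times H^{m-2}\times H^s$.

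If $T$ is small in terms of $M_1$ and $M_2$, interpolation keeps these triples as close as we wish to their initial value in that space. Each element of $\mathfrak X$ then defines a curve $u(t)$ with $\theta=\pd_t\gamma=K_a^{-1}\pd_t\varkappa$. Its coefficients satisfy (H1) with a constant independent of $M_1$ and $M_2$. By \eqref{kapreg}, $\|u\|_{N,\alpha}\le C(M_1)$. Differentiating $\pd_t\varkappa=K_a\theta$ gives $\|\pd_tu\|_{N-\nu,0}\le C(M_1,M_2)$, so (H2) follows from Lemma \ref{lem non} at level $N$.

Using the coefficients of $u$ and the same initial values, solve
\[
\Box\varkappa^\sharp+\alpha^2KG\varkappa^\sharp=F_a(u),\qquad\pd_tY^{\sharp e}+W^{-e}\cdot\nabla Y^{\sharp e}=\QQ^e(u).
\]
We apply Proposition \ref{prop lin}(ii), together with \eqref{transp}, \eqref{tame} and \eqref{Fa} at level $N$. This gives
\[
[\varkappa^\sharp]_\sigma+\|Y^\sharp\|_N\le C_0e^{C(M_1,M_2)T}\big(1+C(M_1)T\big),
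\]
with $C_0$ independent of $M_1$ and $M_2$. The equations then bound $|\pd_t^2\varkappa^\sharp|_{\sigma-\nu}+\|\pd_tY^\sharp\|_{N-1}$ in terms of this quantity and $M_1$. Choosing $M_1$, then $M_2$, and then $T$, we obtain a map from $\mathfrak X$ to itself.

This map is continuous. Indeed, along a convergent sequence the coefficients and sources converge in lower norms. Every limit point of the images therefore solves the limiting linear problems, whose solutions are unique. Schauder's theorem gives a fixed point. Since $K_a$ is injective, \eqref{kapeq} shows that the fixed point satisfies \eqref{gameq}.
\end{proof}

\subsection{Energy estimates}
\begin{prop}\label{prop energy}
Let $s\le s'<s+\frac12$ and $N\ge\max(6,s')$. Let $u\in L^\infty_t\HH^N_\alpha$ be a solution with values in $\BB^s_\alpha(M)$. Then
\[
\|u(t)\|_{s',\alpha}\le C(M)\big(1+\|u(0)\|_{s',\alpha}\big).
\]
\end{prop}
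\begin{proof}
Let $\sigma=s'-\frac52$, so that $0<\sigma<m-\frac32$. By \eqref{kapreg} and $\pd_t\kappa=d\kappa(\gamma)\theta$,
\[
1+\|u\|_{s',\alpha}\approx1+[\kappa]_\sigma+\|Y\|_{s'}.
\]
By \eqref{kapeq} with $a=0$, we have $\Box\kappa+\alpha^2KG\kappa=F_0$. Hypotheses (H1) and (H2) hold by Lemma \ref{lem non} and \eqref{dt}. Apply Proposition \ref{prop lin}(ii) if $\sigma\ge\frac32$. Otherwise $s'+\frac32<N$, and part (i) applies. Estimate $Y$ by \eqref{transp}. With \eqref{tame} and \eqref{Fa}, we obtain
\[
\|u(t)\|_{s',\alpha}\lesssim1+\|u(0)\|_{s',\alpha}+\int_0^t\|u\|_{s',\alpha},
\]
and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Difference estimates and uniqueness}
\begin{prop}\label{prop diff}
Let $u$ and $\tilde u$ be solutions of class $H^s$ with parameters $\alpha\le\tilde\alpha$. Suppose that $u$ takes values in $\BB^s_\alpha(M)$, and that $\tilde u$ satisfies \eqref{gamM} and $\|\tilde u\|_{s,\tilde\alpha}\le M$. Then
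\[
\|(u-\tilde u)(t)\|_{1,\alpha}\le C(M)\big(\|(u-\tilde u)(0)\|_{1,\alpha}+\tilde\alpha-\alpha\big).
\]
If $s\ge3$, then $\tilde\alpha-\alpha$ can be replaced by $\tilde\alpha^2-\alpha^2$.
\end{prop}
\begin{proof}
A tilde marks the quantities defined by $\tilde u$. Put $f=\gamma-\tilde\gamma$ and $\Delta=\|u-\tilde u\|_{1,\alpha}$, so that $\Delta=[f]_{1/2}+\|Y-\tilde Y\|_1$. Averaging \eqref{dkappa} over the segment from $\tilde\gamma$ to $\gamma$ gives $\kappa-\tilde\kappa=(K+\sfc)f$. The averaged coefficient $\sfa$ satisfies (H1) and (H2), and $\alpha|\sfc|_{m-1/2}\lesssim1$. By \eqref{gameq},
\[
\Box f+\alpha^2GKf=(F-\tilde F)+(\tilde\Box-\Box)\tilde\gamma-\alpha^2G(\sfc f)+\alpha^2(\tilde G-G)\tilde\kappa+(\tilde\alpha^2-\alpha^2)\tilde G\tilde\kappa .
\]
We estimate the right side in $H^{1/2}$.

By \eqref{lip} with $r=1$, the first term is $O(\Delta+\tilde\alpha^2-\alpha^2)$. The second is $O(\Delta)$, because $\nabla\tilde\theta$ and $\nabla^2\tilde\gamma$ lie in $H^{m-1}$. For the next two, use \eqref{prod} and Lemma \ref{lem DN}(b) with $(\tau,\tau_1,\tau_2)=(\frac32,2,m-\frac12)$:
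\[
\alpha^2|G(\sfc f)|_{\frac12}+\alpha^2|(\tilde G-G)\tilde\kappa|_{\frac12}\lesssim\alpha|f|_2\big(\alpha|\sfc|_{m-\frac12}+\alpha|\tilde\kappa|_{m-\frac12}\big)\lesssim\Delta .
\]
Finally, $|\tilde G\tilde\kappa|_{1/2}\lesssim1+|\tilde\gamma|_{7/2}$. This is $O(1/\tilde\alpha)$ in general, and $O(1)$ if $s\ge3$.

Since $m>2$, the quantity $[f]_2$ is bounded, and Proposition \ref{prop lin}(i) applies with $\sigma=\frac12$. Next, omitting the index $e$,
\[
(\pd_t+W\cdot\nabla)(Y-\tilde Y)=\QQ-\tilde\QQ-(W-\tilde W)\cdot\nabla\tilde Y,
\]
and the right side is $O(\Delta)$ in $H^1$. We conclude by \eqref{transp} and Gronwall's inequality.
\end{proof}

In particular, a solution with values in some $\BB^s_\alpha(M)$ is the only solution of class $H^s$ with its datum.

\subsection{Construction of rough solutions}\label{sec rough}
We now prove Theorem \ref{thm lim}(1). Let $u_0\in\BB^s_\alpha(M)$. Regularize $\gamma_0$ and $\theta_0$ by $\chi(2^{-k}\Lambda)$. To regularize $Y_0$, extend it from each $\Om_*^\pm$ by a fixed extension operator, apply $\chi(2^{-k}|D|)$, restrict, and apply $\Pb$. The resulting smooth data $u_0^k$ satisfy \eqref{lincon}. For $k\ge k_0(M)$ they lie in $\BB^s_\alpha(M_0)$, with $M_0=M_0(M)$.

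Let $d_l$ be the $\HH^s_\alpha$ norm of the $l$-th dyadic block of the extended datum, and put
\[
c_k=2^{-k/4}+\sum_{l\ge0}2^{-|k-l|/4}d_l .
\]
Then $\sum c_k^2\lesssim1$, $c_{k+1}\approx c_k$, and
\begin{equation}\label{env}
\|u_0^{k+1}-u_0^k\|_{1,\alpha}\lesssim2^{-k(s-1)}c_k,\qquad1+\|u_0^k\|_{s+\frac14,\alpha}\lesssim2^{k/4}c_k .
\end{equation}

\emph{Step 1: a uniform lifespan.} Fix $N\ge s+4$. By Propositions \ref{prop exist}, \ref{prop equiv} and \ref{prop diff}, $u_0^k$ generates a solution $u^k$ that is locally bounded in $\HH^N_\alpha$. We continue it for as long as it has this property and satisfies the conditions in the next paragraph.

Choose $s_0\in(\frac52,s)$ with $s<s_0+\frac12$. As long as $u^k$ stays in $\BB^{s_0}_\alpha(2M_0)$, Proposition \ref{prop energy} gives $\|u^k\|_{s,\alpha}\le C(M)$. By \eqref{dt} and interpolation,
\[
\|u^k(t)-u_0^k\|_{s_0,\alpha}\le C(M)\,t^{2(s-s_0)/3}.
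\]
So there is $T=T(M)$ before which $u^k$ cannot leave $\BB^{s_0}_\alpha(2M_0)$. Repeated use of Proposition \ref{prop energy}, raising the index by at most $\frac14$ each time, bounds $u^k$ in $\HH^N_\alpha$ on this interval. If $u^k$ stopped before time $T$, we could restart it from its weak limit by Proposition \ref{prop exist}. Hence all $u^k$ exist on $[0,T]$, with values in $\BB^s_\alpha(C)$ for some $C=C(M)$.

\emph{Step 2: convergence.} By \eqref{env} and Propositions \ref{prop energy} and \ref{prop diff}, the differences $w_k=u^{k+1}-u^k$ satisfy
\[
\|w_k\|_{1,\alpha}\lesssim2^{-k(s-1)}c_k,\qquad\|w_k\|_{s+\frac14,\alpha}\lesssim2^{k/4}c_k
\]
on $[0,T]$. After extension, the $l$-th dyadic block of $w_k$ thus has $\HH^s_\alpha$ norm $O(2^{-|k-l|/4}c_k)$. By Young's inequality, $u^k$ converges in $C([0,T];\HH^s_\alpha)$ to a limit $u$, and
\begin{equation}\label{tail}
\sup_{[0,T]}\|u-u^k\|_{s,\alpha}^2\lesssim\sum_{l\ge k}c_l^2 .
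\end{equation}
The limit solves the reduced system. By Proposition \ref{prop equiv} it solves (MHD)--(BC).

If $u_0\in\HH^{s_1}_\alpha$ with $s_1>s$, take $N\ge s_1+4$. Repeated use of Proposition \ref{prop energy} bounds the $u^k$ in $\HH^{s_1}_\alpha$ on $[0,T]$, uniformly in $k$. Step 2 then applies with $s_1$ in place of $s$. This proves Theorem \ref{thm lim}(1).

\subsection{Continuous dependence and the vanishing surface tension limit}
Let $u_{0,i}\to u_0$ in $\HH^s_\alpha$, with all data in $\BB^s_\alpha(M)$. The sequences $(c_k)$ attached to $u_{0,i}$ converge in $\ell^2$. So the right side of \eqref{tail} tends to zero as $k\to\infty$, uniformly in $i$. For fixed $k$, Proposition \ref{prop diff} gives $u_i^k\to u^k$ in $C([0,T];\HH^1_\alpha)$, and these solutions are bounded in $\HH^{s+1/4}_\alpha$. By interpolation they converge in $C([0,T];\HH^s_\alpha)$. Therefore $u_i\to u$ in that space.

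Every state with $\alpha>0$ or $\Upsilon>0$ has a neighborhood contained in some $\BB^s_\alpha(M)$. This proves Theorem \ref{thm st} and the sufficiency in Theorem \ref{thm syro}.

The rates in Theorem \ref{thm lim}(2) are Proposition \ref{prop diff}, applied with the parameters $0$ and $\alpha$. The hypothesis on the data says that the sequences $(c_k)$ attached to $u_0^\alpha\in\HH^s_\alpha$ converge in $\ell^2$ to the one attached to $u_0^0\in\HH^s_0$. For fixed $k$, the regularized solutions converge in $C([0,T];\HH^1_0)$ and are bounded in $\HH^{s+1/4}_0$. The constant in \eqref{tail} is independent of $\alpha$, so the preceding argument gives convergence in $C([0,T];\HH^s_0)$. The proof of Theorem \ref{thm lim} is complete.

\section{Optimality of the Assumptions}\label{sec ill}

\subsection{Necessity of the Syrovatskij condition}
Let $\alpha=0$. Suppose that a state $(\gamma_0,\theta_0,Y_0)$ satisfies $\Sy(\xi,\xi)\le0$ for some nonzero covector $\xi$ at a point $x_0\in\Sigma$.

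We first make two arbitrarily small perturbations. Add to $v_+\circ\Phi$ a field $J^{-1}D\Phi(\nabla y\times\nabla\phi)$, with $\phi$ smooth, small and supported near $x_0$. This preserves the constraints, and a suitable choice of $\phi$ increases $|\jump{v'}\cdot\xi|$ at $x_0$. Hence we may assume
\begin{equation}\label{neg}
\Sy(\xi,\xi)<0\quad\text{at }x_0 .
\end{equation}
This condition is open, so we may also assume that $\gamma_0$ is smooth. We now keep $\gamma_0$ and $Y_0$ fixed and vary $\theta_0$.

Take coordinates $x\in\R^2$ on $\Sigma$ centered at $x_0$. Fix a real cutoff $\eta\in C_c^\infty$, supported in the coordinate patch and equal to $1$ near $0$. For large $\lambda$, put
\[
w_\lambda(x)=\lambda^{1/2}\eta(\lambda^{1/2}x)e^{i\lambda x\cdot\xi},\qquad I_\lambda(\theta)=\int_{\R^2}\langle D\rangle^m(\eta\theta)\,w_\lambda\,dx .
\]

\begin{lem}\label{lem packet}
If \eqref{neg} holds, $\gamma_0$ is smooth, and the datum generates a solution of class $H^s$ on some interval $[0,T]$, then $I_\lambda(\theta_0)=O(\lambda^{-1/2})$ as $\lambda\to\infty$.
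\end{lem}
\begin{proof}
By Proposition \ref{prop equiv} and \eqref{tame}, $\Box\gamma\in L^\infty_tH^m$. The coefficients of $\Box$ are bounded in $H^m$, and by \eqref{dt} they are Lipschitz in $(t,x)$. Cut them off outside a neighborhood of the support of $\eta$, and keep only the second order part of $\Box$ in the coordinates. Then $\Box(\eta\gamma)\in L^\infty_tH^m(\R^2)$. By the Kato--Ponce commutator estimate \cite{KP}, $f=\langle D\rangle^m(\eta\gamma)$ satisfies
\[
f\in L^\infty_tH^1,\qquad\pd_tf\in L^\infty_tL^2,\qquad\Box f\in L^\infty_tL^2 .
\]
Let $\Box_0$ be $\Box$ with its coefficients frozen at $(t,x)=(0,0)$, and let $b_0=b(0,0)$. Then
\[
\Box_0f=r_0+\Div r_1,\qquad r_0\in L^\infty_tL^2,\qquad|r_1|\lesssim(t+|x|)\,|\nabla_{t,x}f| .
\]

Write $\Sy(\xi,\xi)=-\mu^2$ at $(0,0)$, with $\mu>0$, and set $w=e^{-\lambda(\mu+ib_0\cdot\xi)t}w_\lambda$. The terms of order $\lambda^2$ in $\Box_0w$ cancel. What remains has $L^2$ norm $O(\lambda^{3/2}e^{-\mu\lambda t})$, and its Fourier transform decays rapidly on the scale $\lambda^{1/2}$ away from $\lambda\xi$. Hence
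\[
\|\Box_0w\|_{H^{-1}}\lesssim\lambda^{1/2}e^{-\mu\lambda t}.
\]
Consider
\[
H(t)=\int\big((\pd_tf+2b_0\cdot\nabla f)w-f\pd_tw\big)\,dx .
\]
Since $|x|\lesssim\lambda^{-1/2}$ on the support of $w$,
\[
|H'(t)|=\Big|\int(w\,\Box_0f-f\,\Box_0w)\,dx\Big|\lesssim(\lambda^{1/2}+\lambda t)e^{-\mu\lambda t}.
\]
Also $|H(T)|\lesssim\lambda e^{-\mu\lambda T}$, so $H(0)=O(\lambda^{-1/2})$. Finally, $f(0)$ is a Schwartz function, and thus $H(0)-I_\lambda(\theta_0)$ decays faster than any power of $\lambda$.
\end{proof}

The functions $\lambda^{-m}\Pi\overline{w_\lambda}$ are bounded in $H^m$, and the values of $I_\lambda$ on them stay away from zero. So the functionals $\lambda^{1/2}I_\lambda$ on $\Pi H^m$ have norms tending to infinity. By the Banach--Steinhaus theorem, $\sup_\lambda\lambda^{1/2}|I_\lambda(\theta)|=\infty$ for a dense set of real $\theta\in\Pi H^m$. Choose such a $\theta$ so close to $\theta_0$ that \eqref{neg} still holds. By Lemma \ref{lem packet}, the datum $(\gamma_0,\theta,Y_0)$ generates no solution of class $H^s$. This completes the proof of Theorem \ref{thm syro}.

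\subsection{The threshold \texorpdfstring{$s=\frac52$}{s=5/2}}\label{sec thr}
Let $\frac32<s\le\frac52$. We use two results on the Euler equations in $\R^3$. In both, $\epsilon'>0$ is arbitrary.
\begin{itemize}
\item If $s<\frac52$, there is a solenoidal $V_0\in C_c^\infty$ with $\|V_0\|_{H^s}\le\epsilon'$ whose classical solution satisfies $\|V(t_*)\|_{\dot H^s}\ge1/\epsilon'$ at some time $t_*\le\epsilon'$ \cite[Theorem 1.1]{Luo}.
\item There is a finite energy solution on $[0,1]$, with bounded and compactly supported vorticity, such that $\|V(0)\|_{H^{5/2}}\le\epsilon'$ and $V\notin L^\infty([0,t_0];H^{5/2})$ for every $t_0>0$. This is the three-dimensional compact case of \cite{BL}, applied to the zero background.
\end{itemize}
These solutions are bounded and satisfy $\|\nabla V\|_{L^q}\le Cq$ for $2\le q<\infty$. Let $V'\in L^\infty_tH^s$ be a weak solution with the same datum. Since $H^s\subset H^1\cap L^\infty$,
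\[
\frac d{dt}\|V-V'\|_{L^2}^2\le Cq\,\|V-V'\|_{L^2}^{2-2/q},
\]
and Yudovich's argument gives $V=V'$. Therefore the following statement is \emph{false}.
\begin{enumerate}
\item[(E)] There is $\epsilon_1>0$ such that each solenoidal $V_0$ with $\|V_0\|_{H^s}<\epsilon_1$ generates a weak solution on $[0,\epsilon_1]$ with $\sup_t\|V(t)\|_{H^s}\le1/\epsilon_1$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm ill}]
Let $\Gamma_0=\{x_3=0\}$, $h_{0+}=\beta(x_3)(1,0,0)$ and $h_{0-}=\beta(x_3)(0,1,0)$, where $\beta\in C_c^\infty(-\frac14,\frac14)$ and $\beta(0)=1$. With $v=0$ and $p=0$, this is an equilibrium with $\Upsilon>0$. Suppose that the theorem fails for some $\epsilon$. We shall deduce (E).

Consider a smooth solution with datum $(\Gamma_0,v_0,h_0)$. It conserves
\[
\frac12\sum_\pm\rho_\pm\int_{\Om_t^\pm}(|v|^2+|h|^2)\,dx+\alpha^2\,\mathrm{Area}(\Gamma_t).
\]
Let $\Xi$ be the flow map of $v_+$. Then $h_+\circ\Xi=\beta\,\pd_1\Xi$, and $\Xi(x)-x$ is periodic in $x_1$. By Jensen's inequality, $\int|h_+|^2\ge\int|h_{0+}|^2$. The same holds for $h_-$, using $x_2$. The surface $\Gamma_t$ projects onto all of $\T^2$, so its area is at least that of $\Gamma_0$. Consequently
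\begin{equation}\label{kin}
\sum_\pm\rho_\pm\|v(t)\|^2_{L^2(\Om_t^\pm)}\le\sum_\pm\rho_\pm\|v_0\|^2_{L^2(\Om_0^\pm)}.
\end{equation}

Let $V_0\in C_c^\infty(\R^3)$ be solenoidal, with $\|V_0\|_{H^s}<c\epsilon$ for a small constant $c$. Put $x_*=(0,0,\frac12)$. For large $\lambda$, set
\[
\mu=\lambda^{5/2-s}\ge1,\qquad v_0(x)=\mu\lambda^{-1}V_0(\lambda(x-x_*)).
\]
Then $\|v_0\|_{H^s}<\epsilon$ and $\|v_0\|_{L^2}=\lambda^{-s}\|V_0\|_{L^2}$. By assumption there is a smooth solution on $[0,\epsilon]$ with $\|v_\pm\|_{H^s}\le1/\epsilon$, and hence $|v|\le C/\epsilon$.

The interface and the support of $h$ move with the fluid. So they do not meet the ball $B(x_*,\frac18)$ for $t\le c\epsilon$, and $v$ solves the Euler equations there. Take a cutoff $\eta$ supported in this ball and equal to $1$ on $B(x_*,\frac1{16})$. Define
\[
V^\lambda(t,x)=\lambda\mu^{-1}(\eta v)(t/\mu,\,x_*+x/\lambda),\qquad0\le t\le c\epsilon .
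\]
This field solves the Euler equations in $B(0,\lambda/16)$, with datum $V_0$. Its $\dot H^s$ norm is at most $C/\epsilon$ by scaling. Its $L^2$ norm is at most $C\|V_0\|_{L^2}$ by \eqref{kin}.

For each solenoidal $\varphi\in C_c^\infty(\R^3)$, the functions $t\mapsto\int V^\lambda\cdot\varphi$ are uniformly Lipschitz for large $\lambda$. Any weak $L^2$ limit of $V^\lambda(t)$ is solenoidal, and is therefore determined by these pairings. So along a subsequence, $V^\lambda(t)$ converges for every $t$, weakly in $H^s$ and strongly in $L^2_{\rm loc}$. The limit is a weak Euler solution on $[0,c\epsilon]\times\R^3$, with datum $V_0$ and $H^s$ norm at most $C/\epsilon$.

By density and the same compactness argument, this conclusion extends to all solenoidal $V_0$ with $\|V_0\|_{H^s}<c\epsilon$. Thus (E) holds, which is a contradiction.
\end{proof}

\end{document}
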